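\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\F}{\mathbb F_q}

\title{Explicitly approaching the Moore bound in fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph with $n$ vertices and maximum degree $d\ge3$ has diameter at least $\log_{d-1}n-2$. For every fixed $d$ such that $d-1$ is a prime power, we construct arbitrarily large graphs of maximum degree at most $d$ and diameter
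$$\log_{d-1}n+O\bigl((\log\log n)^2\bigr).$$
The neighbors of a vertex, and a path of at most this length between any two given vertices, can be computed deterministically in time polynomial in $\log n$. For degree three, the best explicit bound we know of in the literature is $1.413\log_2 n$. Our graphs are assembled from coset graphs of $\PGL_2(\mathbb F_{q^K})$, and the paths come from Euclid's algorithm for polynomials. We also obtain the same diameter bound for every prescribed order $n$.
\end{abstract}

\section{Introduction}

How small can the diameter of a large network be when its degree is fixed, and can the short paths be found? Write $n_k(d)$ for the largest order of a graph with maximum degree at most $d$ and diameter at most $k$. Counting non-backtracking walks gives the \emph{Moore bound}
\begin{equation}\label{eq:moore}
  n_k(d)\le M_k(d):=1+d\sum_{j=0}^{k-1}(d-1)^j .
\end{equation}
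For $d\ge3$ we have $M_k(d)\le3(d-1)^k$, so a graph of order $n$ and maximum degree $d$ has diameter at least $\log_{d-1}n-2$. The surveys~\cite{Chung,MS} describe the history of the problem.

The regime of fixed diameter is now well understood. Cames van Batenburg and Korsky~\cite{CK} proved Bollob\'as' conjecture that $n_k(d)=(1+o(1))d^k$ as $d\to\infty$, using partial flags over a finite field. Isham, Lakhotia, Monroe and Petrini~\cite{ILMP} obtained smaller degrees from the same geometry, and Garbe~\cite{Garbe} showed that $M_k(d)-n_k(d)$ is nevertheless unbounded. In all of these flag graphs the degree is at least exponential in the diameter.

When the degree is fixed and the graph grows, there is a wide gap between what is known to exist and what has been constructed. Bollob\'as and Fernandez de la Vega~\cite{BV} proved that a random $d$-regular graph typically has diameter $\log_{d-1}n+\log_{d-1}\log n+O(1)$, and Bollob\'as and Chung~\cite{BC} proved a similar bound for a cycle with a random matching. These results provide neither a succinct description of the graph nor a fast way to find its short paths. The classical explicit constructions lose a constant factor in the diameter. For the Ramanujan graphs of~\cite{LPS,Mor}, the spectral gap gives diameter at most $2\log_{d-1}n+O(1)$. In degree three, Jerrum and Skyum~\cite{JS} achieved about $1.47\log_2n$, and Capalbo~\cite{Cap} lowered this to $1.413\log_2n$. For large degrees, the graphs of Canale and G\'omez~\cite{CG} have order greater than $(0.629\,d)^k$, which is again exponentially far from~\eqref{eq:moore}.

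We replace the constant factor by a small additive term, and we also solve the routing problem.

\begin{theorem}\label{thm:main}
For every prime power $q$ and every positive integer $m$, there is a graph $G_{m,q}$ with maximum degree at most $q+1$, at least $q^m$ vertices, and
\begin{equation}\label{eq:main}
  \diam G_{m,q}\le m+137\,(1+\log_2m)(1+\log_qm).
\end{equation}
Its vertices are encoded by strings of $O(m\log q)$ bits. Deterministic algorithms running in time polynomial in $m$ and $q$ recognize the vertices, list the neighbors of a vertex, and join any two given vertices by a path whose length is at most the right-hand side of~\eqref{eq:main}.
\end{theorem}

Thus, for fixed $d=q+1$, we obtain explicit graphs of diameter at most $k$ and order at least $M_k(d)/k^{O(\log k)}$. The case $q=2$ gives maximum degree three and diameter $\log_2n+O((\log\log n)^2)$.

The construction starts from a coset graph of $\PGL_2(R)$, where $R$ is the field with $q^K$ elements. A group element is described by $3K$ digits in $\F$, and $K$ of these record the image of a base point of the projective line over $R$. Every point of that line is a ratio of two polynomials of degree at most $K/2$. Euclid's algorithm turns this ratio into a path of length at most $K$. So, from any starting element, we can set $K$ digits in $K$ steps, at the price of scrambling the other $2K$. We regard the scrambled digits as an element of a smaller group and repeat. After $O(\log m)$ rounds, all $m$ digits are correct. It remains to pass between the coset graphs, whose degrees are already saturated. For this we subdivide a sparse set of edges, and we take enough copies of each graph that any short path misses the subdivided edges in one of them.

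The order of the graph can also be prescribed exactly.

\begin{corollary}\label{cor:order}
There is an absolute constant $C$ with the following property. For every prime power $q$ and every $n\ge16$, one can construct, in time polynomial in $n$ and $q$, a graph with exactly $n$ vertices, maximum degree at most $q+1$, and diameter at most
$$\log_qn+C(\log_2\log_2n)^2.$$
\end{corollary}

These results fall short of the main question left open in~\cite{CK}, due to Bermond and Bollob\'as~\cite{BB}, of whether $n_k(d)/M_k(d)\to1$ whenever both $k$ and $d$ tend to infinity. They also give no new lower bound on $n_k(d)$ for fixed $d$, since random graphs have a smaller additive term. What is new is that the Moore bound is approached this closely by an explicit construction with efficient routing.

Several ingredients are classical. The coset graph in Section~\ref{sec:euclid} is modelled on the quotient of the Bruhat--Tits tree of $\PGL_2(\F((t^{-1})))$ by a principal congruence subgroup; see~\cite[Chapter~II]{Serre}. Writing a residue as a small fraction is Thue's lemma, and Euclid's algorithm has been used to find short words in matrix groups, for example by Larsen~\cite{Lar}. Correcting coordinates in successive blocks is familiar from the cube-connected cycles~\cite{PV}. The only outside result needed in the proofs is Shoup's algorithm for finding irreducible polynomials~\cite{Shoup}.

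\section{Euclidean routes between cosets}\label{sec:euclid}

Fix a prime power $q$, an integer $K\ge2$, and an irreducible polynomial $N\in\F[t]$ of degree $K$. Let $R:=\F[t]/(N)$. We identify each $\gamma\in R$ with a polynomial $\sum_i\gamma_it^i$ of degree less than $K$, so that $\gamma_i=0$ for $i\ge K$. The group $\Lambda:=\PGL_2(R)$ acts on the projective line $R\cup\{\infty\}$, where $p\in R$ stands for $[p:1]$ and $\infty$ stands for $[1:0]$. For $p,\gamma\in R$ and $\alpha\in R^*$, put
$$\sigma(p):=\begin{pmatrix}p&1\\1&0\end{pmatrix},\qquad
  h(\alpha):=\begin{pmatrix}\alpha&0\\0&1\end{pmatrix},\qquad
  u(\gamma):=\begin{pmatrix}1&\gamma\\0&1\end{pmatrix},$$
and let $\sigma(\infty)$ be the identity. Then $\sigma(p)\infty=p$, and the stabilizer of $\infty$ consists of the elements $h(\alpha)u(\gamma)$. Hence every $g\in\Lambda$ has a unique expression
\begin{equation}\label{eq:coordinates}
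  g=\sigma(p)\,h(\alpha)\,u(\gamma),
  \qquad p=g\infty,\quad\alpha\in R^*,\quad\gamma\in R.
\end{equation}

Consider the subgroups
$$P:=\PGL_2(\F),\qquad
  B_j:=\{h(a)u(f):a\in\F^*,\ \deg f\le j\}\quad(0\le j\le K-1).$$
We have $|B_j|=(q-1)q^{j+1}$. Moreover, $P\cap B_1=B_0$, and this subgroup has index $q+1$ in $P$.

Define a graph $\Gamma=\Gamma_K$ as follows. Its vertices of \emph{level} $0$ are the cosets $gP$, and its vertices of level $j$, for $1\le j\le K-1$, are the cosets $gB_j$. Each coset $gB_0$ gives an edge from $gP$ to $gB_1$. For $1\le j\le K-2$, each coset $gB_j$ gives an edge from $gB_j$ to $gB_{j+1}$. We name every edge by the coset that gives it. The graph is simple because $P\cap B_1=B_0$. A vertex of level $0$ has $q+1$ neighbors, and any other vertex has $q$ neighbors one level down and at most one neighbor one level up. Thus $\Delta(\Gamma)\le q+1$. Since $|\Lambda|<q^{3K}$, summing the indices of the subgroups gives
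\begin{equation}\label{eq:gamma-size}
  |V(\Gamma)|\le q^{3K},\qquad |E(\Gamma)|\le q^{3K}.
\end{equation}

\begin{lemma}\label{lem:route}
For every $g\in\Lambda$ and $p\in R$, there is an element $g'\in\Lambda$ with
$$g'\infty=p\qquad\text{and}\qquad\dist_\Gamma(gP,g'P)\le K.$$
\end{lemma}

\begin{proof}
Write $g^{-1}p=[\xi_1:\xi_2]$. The equation $f_1\xi_2=f_2\xi_1$ in $R$ imposes $K$ linear conditions over $\F$ on a pair of polynomials $f_1,f_2$. Pairs of degree at most $\lfloor K/2\rfloor$ form a space of dimension $2\lfloor K/2\rfloor+2>K$, so one nonzero such pair is a solution. Its greatest common divisor has degree less than $K$ and is therefore invertible in $R$. After dividing by it, we have coprime $f_1,f_2$ of degree at most $\lfloor K/2\rfloor$ with $[f_1:f_2]=g^{-1}p$. The lemma follows, with $g'=gA$, from the next claim.

\emph{If $f_1,f_2\in\F[t]$ are coprime and $\delta:=\max(\deg f_1,\deg f_2)\le K-1$, then there is $A\in\Lambda$ such that $A\infty=[f_1:f_2]$ and $\dist_\Gamma(gP,gAP)\le2\delta$ for all $g\in\Lambda$.}

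We use induction on $\deg f_1+\deg f_2$, with the convention $\deg0=-1$. If $\delta=0$, then $A$ can be chosen in $P$. Suppose that $\delta\ge1$. Interchanging $f_1$ and $f_2$ amounts to replacing $A$ by $\sigma(0)A$, and $g\sigma(0)P=gP$. So we may assume that $\deg f_1=\delta$, and then $f_2\ne0$ by coprimality. Divide with remainder:
$$f_1=ff_2+f_3,\qquad\deg f_3<\deg f_2=\delta-\deg f.$$
Let $A'$ be given by induction for the pair $(f_3,f_2)$, and put $A:=u(f)A'$. Then $A\infty=[f_1:f_2]$. The elements $g$ and $gu(f)$ lie in the same coset of $B_{\deg f}$. Climbing to that coset and descending again shows that
$$\dist_\Gamma(gP,gu(f)P)\le2\deg f;$$
for $\deg f=0$ the two vertices coincide. By induction, the distance from $gu(f)P$ to $gu(f)A'P$ is at most $2(\delta-\deg f)$. Adding the two bounds proves the claim.
\end{proof}

We next partition the edges into many classes, each of which comes close to every vertex. For $a\in\F^*$ we have
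$$h(\alpha)u(\gamma)\cdot h(a)u(f)=h(a\alpha)\,u(a^{-1}\gamma+f).$$
Consequently every coset $gB_j$ contains exactly one element~\eqref{eq:coordinates} with $\alpha$ monic and $\gamma_0=\cdots=\gamma_j=0$. We call $(p,\alpha,\gamma)$ the \emph{normal form} of the coset. For $j\ge1$, the $q$ cosets of $B_{j-1}$ inside $gB_j$ have the normal forms $(p,\alpha,\gamma+ct^j)$ with $c\in\F$. In other words, descending from level $j$ means choosing the digit $\gamma_j$.

Fix an integer $r$ with $1\le r\le K-1$. The \emph{tag} of an edge $gB_j$ with normal form $(p,\alpha,\gamma)$ is
$$(\gamma_{j+1},\ldots,\gamma_{j+r})\in\F^{\,r}.$$

\begin{lemma}\label{lem:tags}
Let $w\in\F^{\,r}$.
\begin{enumerate}[\rm(i)]
\item Each coset of $B_r$ contains exactly one edge $gB_0$ with tag $w$.
\item From every vertex of $\Gamma$ there is a walk of length at most $2r$ whose last edge has tag $w$.
\end{enumerate}
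\end{lemma}

\begin{proof}
Descending $r$ times from a vertex of level $j\ge r$ means choosing $\gamma_j,\ldots,\gamma_{j-r+1}$ freely. These digits form the tag of the last edge traversed, so exactly one of the $q^r$ descents ends with tag $w$. Taking $j=r$ gives (i). It also gives (ii) for vertices of level at least $r$. From a lower vertex, first climb to level $r$.
\end{proof}

\section{The subdivided coset construction}

Fix $m\ge1$ and put $r:=\lfloor\log_qm\rfloor+1$, so that $m<q^r$. The elements of $X:=\F^{\,m}$ are called \emph{states}. We build $G_{m,q}$ in three steps.

\smallskip
\noindent\emph{Stages.}
Set $m_1:=m$. As long as $m_i\ge3r+3$, put
$$K_i:=\lfloor m_i/3\rfloor,\qquad m_{i+1}:=m_i-K_i.$$
Let $s\ge0$ be the number of integers $K_i$ so defined. Each of them is at least $r+1$, so Section~\ref{sec:euclid} applies with $K=K_i$. Write $R_i$ for the corresponding field. We have
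\begin{equation}\label{eq:stages}
  \sum_{i=1}^sK_i\le m,\qquad m_{s+1}\le3r+2,\qquad s\le2\log_2m.
\end{equation}
For the last inequality, note that $m_{i+1}-2\le\frac23(m_i-2)$. If $s\ge1$, then $m_s\ge6$, and hence $4\le(2/3)^{s-1}m$.

The \emph{window} of stage $i$ consists of the coordinates $m_i-3K_i+1,\ldots,m_i$. We read the window of a state $x$ as three consecutive blocks $\gamma,\alpha,p\in R_i$, so that $p$ occupies the coordinates $m_{i+1}+1,\ldots,m_i$. Let $y_i(x)$ be the list of entries of $x$ outside the window. When $\alpha\ne0$, put
$$g_i(x):=\sigma(p)h(\alpha)u(\gamma).$$

\smallskip
\noindent\emph{Ports.}
For every stage $i$, every $y\in\F^{\,m-3K_i}$ and every $w\in\F^{\,r}$, take a separate copy $\Gamma(i,y,w)$ of $\Gamma_{K_i}$, and subdivide each edge with tag $w$ once. The subdividing vertices are called \emph{ports}. Consider a port of $\Gamma(i,y,w)$ whose edge has normal form $(p,\alpha,\gamma)$. Its \emph{home} is the state with blocks $\gamma,\alpha,p$ in the window of stage $i$ and with $y$ outside it; if $p=\infty$, we use the block $0$ in place of $p$.

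\smallskip
\noindent\emph{Links.}
States and ports together are called \emph{terminals}. The following pairs of terminals are \emph{linked}:
\begin{enumerate}[(a)]
\item two states that differ in exactly one coordinate;
\item a state $x$ for which $g_i(x)$ is defined, and the port of $\Gamma(i,y_i(x),w)$ on the unique edge $\tilde gB_0\subseteq g_i(x)B_r$ with tag $w$, for each $i$ and $w$;
\item a port and its home.
\end{enumerate}
A state has fewer than $qm$ links of type (a) and at most $sq^r$ of type (b). It has at most $\sum_i2K_i\le2m$ links of type (c). Indeed, once the stage is fixed, the home determines $y$, $\alpha$ and $\gamma$, and leaves at most two choices for $p$ and $K_i$ choices for the level; the edge then determines $w$. A port has at most $|B_r|+1\le q^{r+2}$ links. Since $s\le m<q^r$, every terminal has at most $q^{2r+2}$ links.

Start with the disjoint union of all the graphs $\Gamma(i,y,w)$ and the set $X$ of isolated vertices. For each terminal, add a complete $q$-ary tree of depth $2r+2$ and join its root to the terminal. Assign the links of that terminal to distinct leaves of its tree. Finally, for each link, add an edge between the two leaves assigned to it. The result is $G_{m,q}$. Each link has become a path of length
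\begin{equation}\label{eq:link}
  2(2r+3)+1=4r+7.
\end{equation}

\begin{proposition}\label{prop:G}
The graph $G_{m,q}$ has maximum degree at most $q+1$, and every state has degree one. Moreover,
\begin{equation}\label{eq:order}
  q^m\le|V(G_{m,q})|\le q^{m+3r+4}
\end{equation}
and
\begin{equation}\label{eq:diameter}
  \diam G_{m,q}\le m+137\,r\,(1+\log_2m).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Degree and order.}
The original vertices of the coset graphs keep their degrees. A port has degree $3\le q+1$, and a state has degree $1$. In the added trees, the leaves have degree at most $2$ and all other vertices have degree $q+1$.

The states give the lower bound in~\eqref{eq:order}. By~\eqref{eq:gamma-size}, each stage contributes at most $q^{m+r}$ original vertices. It contributes at most $q^m$ ports, because for each $y$ an edge of $\Gamma_{K_i}$ is subdivided in exactly one copy. Hence there are at most $q^{m+2r}$ original vertices and at most $(s+1)q^m\le q^{m+r}$ terminals. A terminal and its tree have at most $q^{2r+3}$ vertices together. The upper bound follows.

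\smallskip
\noindent\emph{Reaching a state.}
By Lemma~\ref{lem:tags}(ii), every original vertex of a copy $\Gamma(i,y,w)$ is within distance $2r$ of a port. Every vertex of an added tree is within distance $2r+3$ of its terminal. Every port is linked to its home. By~\eqref{eq:link}, every vertex is therefore within distance $6r+10$ of a state.

\smallskip
\noindent\emph{One stage.}
Let $x$ be a state, let $i$ be a stage, and let $p\in R_i$. We show that there is a state $x'$ with $y_i(x')=y_i(x)$ whose last block in the window is $p$, and which satisfies
\begin{equation}\label{eq:one-stage}
  \dist(x,x')\le K_i+20r+21.
\end{equation}
Using at most one link of type (a) inside the window, we first arrange that $\alpha\ne0$. Let $g:=g_i(x)$ and $y:=y_i(x)$. Lemma~\ref{lem:route} gives an element $g'$ with $g'\infty=p$ and a path $Q$ of length at most $K_i$ from $gP$ to $g'P$ in $\Gamma_{K_i}$. Since $p\ne\infty$, the expression~\eqref{eq:coordinates} for $g'$ defines a state $x'$ with $g_i(x')=g'$ and $y_i(x')=y$.

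There are $q^r>K_i$ tags, so some tag $w$ does not occur on $Q$. The path $Q$ then has its original length in $\Gamma(i,y,w)$. Let $z$ and $z'$ be the ports of this copy that are linked to $x$ and $x'$ by rule (b). The edge carrying $z$ is contained in $gB_r$. Thus we can walk from $z$ up to $gB_r$ and then down to $gP$ along at most $2r$ edges of $\Gamma_{K_i}$. After subdivision this walk has length at most $4r$. The same applies to $z'$ and $g'P$. The route
$$x\ \longrightarrow\ z\ \longrightarrow\ gP\ \overset{Q}{\longrightarrow}\ g'P\ \longrightarrow\ z'\ \longrightarrow\ x',$$
together with the possible initial link, has length at most $3(4r+7)+8r+K_i$. This is~\eqref{eq:one-stage}.

\smallskip
\noindent\emph{Diameter.}
Let $x$ and $x^*$ be states. Starting at $x$, apply~\eqref{eq:one-stage} for $i=1,\ldots,s$ in turn, each time taking for $p$ the coordinates $m_{i+1}+1,\ldots,m_i$ of $x^*$. Stage $i$ changes no coordinate beyond $m_i$. Hence, after stage $i$, the current state agrees with $x^*$ in all coordinates beyond $m_{i+1}$. After the last stage, correct the first $m_{s+1}$ coordinates one at a time by links of type (a).

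Adding the cost of reaching a state from each end and using~\eqref{eq:stages}, we find that any two vertices are at distance at most
\begin{align*}
  &2(6r+10)+\sum_{i=1}^s(K_i+20r+21)+(3r+2)(4r+7)\\
  &\qquad\le m+32r+82r\log_2m+55r^2.
\end{align*}
Since $r\le1+\log_2m$, this proves~\eqref{eq:diameter}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $r\le1+\log_qm$, the bounds on degree, order and diameter follow from Proposition~\ref{prop:G}. It remains to check the algorithmic statements.

By Shoup's theorem~\cite{Shoup}, an irreducible polynomial of degree $K$ over $\F$ can be found deterministically in time polynomial in $K$ and $q$. We use the output of that algorithm to define each field $R_i$.

Encode a coset of $B_j$ by its normal form and level. Encode a coset of $P$ by the lexicographically first of its $q^3-q$ elements in the coordinates~\eqref{eq:coordinates}. An original vertex or a port is encoded by $(i,y,w)$ and its coset, and a state is encoded by itself. A vertex of an added tree is encoded by its terminal and a word of length at most $2r+2$ over $\F$. These strings have $O(m\log q)$ bits and can be recognized in polynomial time.

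Neighbors in the coset graphs are found by arithmetic in $R_i$. A terminal has at most $q^{2r+2}\le m^2q^4$ links, and rules (a)--(c) allow us to list them in polynomial time from either end. We assign them to leaves in lexicographic order. This computes the neighbors of every vertex.

Finally, the proof of~\eqref{eq:diameter} is an algorithm. Each stage solves one linear system over $\F$, runs Euclid's algorithm once, and selects a tag missing from a list of at most $m$ tags. The output is a walk of the required length, and erasing its loops leaves a path.
\end{proof}

\begin{remark}
The term of order $(\log m)^2$ arises because there are about $\log m$ stages, each with an overhead of order $\log m$. A construction with a bounded number of stages would match random graphs up to the constant in the second-order term. The assumption that $d-1$ is a prime power enters through the coset graph of Section~\ref{sec:euclid}, and we do not know a substitute for that graph in other degrees.
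\end{remark}

\section{Graphs of prescribed order}

The states of $G_{m,q}$ have spare degree, and by~\eqref{eq:order} they make up a proportion at least $(qm)^{-O(1)}$ of the vertices. We can therefore adjust the order by attaching shallow trees.

\begin{proof}[Proof of Corollary~\ref{cor:order}]
If $n<q^8$, take a $q$-ary tree on $n$ vertices of depth at most $8$. Otherwise, write $r(m):=\lfloor\log_qm\rfloor+1$, and let $m$ be the largest positive integer with
$$m+3r(m)+4\le\log_qn.$$
Put $r:=r(m)$. By~\eqref{eq:order}, the graph $G_{m,q}$ has at most $n$ vertices. Since $r(m+1)\le r+1$, the maximality of $m$ gives $n<q^{m+3r+8}$.

Distribute the missing vertices among the $q^m$ states so that each state receives at most $q^{3r+8}$ of them. Arrange those assigned to a state as a $q$-ary tree of depth at most $3r+8$, and join its root to the state. The resulting graph has exactly $n$ vertices and maximum degree at most $q+1$. By~\eqref{eq:diameter}, its diameter is at most
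$$m+137\,r\,(1+\log_2m)+2(3r+9).$$
Now $m\le\log_qn\le\log_2n$ and $r\le1+\log_2m$, which gives the stated bound. The running time follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
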